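\documentclass[12pt]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\mW}{\mathcal W}
\newcommand{\bW}{\overline{\mathcal W}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\bv}{\mathbf v}
\newcommand{\ft}{\mathfrak t}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{conjecture}[subsection]{Conjecture}
\theoremstyle{remark}
\newtheorem{example}[subsection]{Example}
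\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Leaves and slices in symmetrizable type]{Note on symplectic leaves and transversal slices in symmetrizable Kac--Moody type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a reductive group, Zhou showed that the generalized affine Grassmannian slice $\overline{\mathcal W}^{\lambda}_{\mu}$ has transversal slice $\overline{\mathcal W}^{\lambda}_{\nu}$ along its leaf $\mathcal W^{\nu}_{\mu}$. We determine all symplectic leaves, their closure order and their transversal slices in every symmetrizable Kac--Moody type, and more generally for the Coulomb branch of any quiver with symmetrizers, with loops allowed. We also show that the normalization of every leaf closure is again the Coulomb branch of a quiver with symmetrizers. As an application we settle the decay and fission conjecture for non-simply laced quivers: it holds up to an explicit multiplicity, which can be larger than one.
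\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a complex reductive group, $\lambda$ a dominant coweight, and $\mu\le\lambda$. The generalized affine Grassmannian slice $\bW^\lambda_\mu$ of Braverman, Finkelberg and Nakajima \cite{BFN19} is a union of pieces $\mW^\nu_\mu$, one for each dominant $\nu$ between $\mu$ and $\lambda$. Muthiah and Weekes \cite{MW19} showed that these are its symplectic leaves. Zhou \cite{Zho20} showed that the transversal slice along $\mW^\nu_\mu$ is $\bW^\lambda_\nu$.

These varieties are Coulomb branches of quivers with symmetrizers \cite{BFN19,NW}, so they are defined for every symmetrizable Cartan matrix. Outside finite type, imaginary roots produce further leaves. Nakajima \cite{Nak15} asked for a description of the leaves of a Coulomb branch, and of their transversal slices, in terms of other Coulomb branches. For quivers, simply laced or not, physicists have proposed the following ``decay and fission'' rule \cite{BSZ}, stated precisely in \cite[Conjecture 1]{BLSS}.

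\begin{conjecture}\label{Conj: DF}
The symplectic leaves of the conical Coulomb branch of a good quiver correspond bijectively to multisets of good or affine subquivers whose dimension vectors add up to at most the given one. The closure order is given by further splitting.
\end{conjecture}

Nakajima and Takayama \cite{NT} found the leaves and slices in affine type $A$. In symmetric Kac--Moody type, Muthiah and Weekes \cite{MW22} constructed Poisson embeddings $\bW^\nu_\mu\subset\bW^\lambda_\mu$ under a goodness hypothesis. The closest work to ours is Webster's \cite{Web26b}. For Coulomb branches without symmetrizers, he reduces leaves and slices to zero-dimensional leaves of smaller theories, and shows that a good theory has one such leaf while an ugly theory has none. He applies this to ordinary quivers, including affine type $A$. Other affine diagrams are left open there, and so is the case of symmetrizers \cite[Remark 2.4]{Web26b}.

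In this note we treat all quivers with symmetrizers and all dimension vectors. A \emph{Cartan datum} consists of a finite set $I$, positive integers $d_i$, and a symmetric form on $\bigoplus_{i\in I}\ZZ\alpha_i$ such that the numbers $c_{ij}=(\alpha_i,\alpha_j)/d_i$ satisfy
$$c_{ij}\in\ZZ_{\le0}\quad(i\ne j),\qquad c_{ii}=2-2g_i,\quad g_i\in\ZZ_{\ge0}.$$
Here $g_i$ is the number of loops at $i$, and $i$ is \emph{real} if $g_i=0$. In finite type the $\alpha_i$ are the simple coroots of $G$. A \emph{vector} is a nonzero sum $\bv=\sum v_i\alpha_i$ with $v_i\in\ZZ_{\ge0}$. It has an unframed Coulomb branch $\cM(\bv)$. Removing the center of mass gives a variety $\cS(\bv)$ of dimension two less, which is the one meant in Conjecture \ref{Conj: DF}. Both are recalled in Section \ref{Sec: Coulomb}.

Put $d(\beta)=\gcd\{d_i:\beta_i\neq0\}$. A vector $\beta$ is \emph{fundamental} if its support is connected and $(\beta,\alpha_i)\le0$ for all $i$. A \emph{null root} is an indivisible fundamental vector $\delta$ with $(\delta,\delta)=0$. We call $\beta$ \emph{exceptional} if $\beta=\beta'+\beta''$ for vectors with disjoint supports such that one of the following holds:
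\begin{itemize}
\item[(E1)] $-(\beta',\beta'')=\lcm(d(\beta'),d(\beta''))$;
\item[(E2)] $\beta'=k\delta$ for a null root $\delta$ and some $k\ge2$, and $-(\delta,\beta'')=d(\delta)$.
\end{itemize}
A vector is \emph{admissible} if it is a simple root, or if it is fundamental and not exceptional. For admissible $\beta$ we put $d_\beta=k\,d(\delta)$ if $\beta=k\delta$ with $\delta$ a null root, and $d_\beta=d(\beta)$ otherwise.

A \emph{decomposition} of $\bv$ is a multiset $\tau=(\beta_1,\dots,\beta_n)$ of admissible vectors with sum $\bv$. Its distinct parts, with the integers $d_\beta$ and their inner products, form a new Cartan datum. The multiplicities of the parts form a vector for this datum, and we write $\cM_\tau$ for its Coulomb branch. Our main result is the following.

\begin{theorem}\label{Thm: Main}
For every Cartan datum and every vector $\bv$:
\begin{itemize}
\item[(1)] The symplectic leaves $L_\tau$ of $\cM(\bv)$ are in bijection with the decompositions $\tau=(\beta_1,\dots,\beta_n)$ of $\bv$, and $\dim L_\tau=2n$.
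\item[(2)] $L_\tau\subset\overline{L}_{\tau'}$ if and only if $\tau'$ refines $\tau$.
\item[(3)] A transversal slice of $L_\tau$ is $\cS(\beta_1)\times\dots\times\cS(\beta_n)$, where each factor is based at any of its zero-dimensional leaves.
\item[(4)] The normalization of $\overline L_\tau$ is $\cM_\tau$, as a Poisson variety. If the distinct parts of $\tau$ are linearly independent and none is a proper multiple of a null root, then $\overline L_\tau\cong\cM_\tau$.
\end{itemize}
\end{theorem}

A pointed Poisson variety $S$ is a transversal slice of a leaf $L$ if the ambient variety is analytically Poisson isomorphic to $L\times S$ near each point of $L$. Our charts are \'etale over a dense open subset of $L$. We do not construct Zariski open charts as in \cite{Zho20}.

Now let $\lambda$ be a dominant weight, with coordinates $\lambda_i\ge0$, and let $\mu\le\lambda$. Add a real vertex $\infty$ with $d_\infty=1$ and $(\alpha_\infty,\alpha_i)=-d_i\lambda_i$. We say that $\nu\le\lambda$ is \emph{$\lambda$-admissible} if $\alpha_\infty+(\lambda-\nu)$ is admissible. Such a $\nu$ is dominant. Write $\mW^\nu_\mu$ for the smooth locus of $\bW^\nu_\mu$.

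\begin{theorem}\label{Thm: KM}
In every symmetrizable type, the leaves of $\bW^\lambda_\mu$ are indexed by pairs consisting of a $\lambda$-admissible $\nu\ge\mu$ and a decomposition $(\beta_1,\dots,\beta_n)$ of $\nu-\mu$, which is empty if $\nu=\mu$. The corresponding transversal slice is
$$\bW^\lambda_\nu\times\cS(\beta_1)\times\dots\times\cS(\beta_n).$$
If all $\beta_a$ are simple roots, then the leaf is $\mW^\nu_\mu$, its closure is $\bW^\nu_\mu$, and its transversal slice is $\bW^\lambda_\nu$.
\end{theorem}

In finite type only the last case occurs, and every dominant $\nu\le\lambda$ is $\lambda$-admissible (Example \ref{Ex: Finite}). For Conjecture \ref{Conj: DF}, call a vector \emph{good} if it is admissible and is neither a simple root nor a proper multiple of a null root. This agrees with the usual meaning of the word (Remark \ref{Rem: Good}). Discarding the simple roots from a decomposition gives a multiset as in the conjecture.

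\begin{corollary}\label{Cor: DF}
A decomposition $(\beta_1,\dots,\beta_n)$ of $\bv$ accounts for exactly
$$\gcd(d_{\beta_1},\dots,d_{\beta_n})/d(\bv)$$
leaves of $\cS(\bv)$, and there are no other leaves. If $\bv$ is good, then $\cS(\bv)$ has an isolated singularity if and only if every admissible vector $\beta<\bv$ is a simple root.
\end{corollary}

So Conjecture \ref{Conj: DF} holds whenever these multiplicities equal one, in particular for framed quivers. It fails in general (Example \ref{Ex: Counter}). The last assertion of the corollary is what Bourget, Lamouret, Soys\"uren and Sperling assumed in their classification of isolated singularities \cite[Theorem 1]{BLSS}, so that classification no longer depends on a conjecture.

Section \ref{Sec: Coulomb} describes the coordinate ring of $\cM(\bv)$. In Section \ref{Sec: Closure} we restrict monopole operators to a leaf and compute its closure. In Section \ref{Sec: Central} we classify the leaves lying over the small diagonal, by unfolding the Cartan datum and applying a theorem of Crawley-Boevey. The results above are deduced in Section \ref{Sec: Slices}.

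\section{Coulomb Branches with Symmetrizers}\label{Sec: Coulomb}

This section is essentially known \cite{BFN18,NW,Web26a}; see also \cite{BF}. We give proofs in the form needed later.

Let $P$ be a finite set with a coloring $p\mapsto i(p)\in I$, having $v_i$ elements of color $i$, and write $d_p=d_{i(p)}$. A subset $S\subset P$ has \emph{content} $\sum_{p\in S}\alpha_{i(p)}$ and indicator function $1_S$. The group $W=\prod S_{v_i}$ acts on $\ft=\CC^P$, with coordinates $w_p$, and on the lattice
$$Y=\{x\in\mathbb Q^P: d_px_p\in\ZZ\text{ for all }p\}.$$
Let $R$ be $\CC[\ft]$ with all $w_p-w_q$, $p\ne q$, inverted. Elements of $R[Y]$ are written $a=\sum a_xu^x$, and the \emph{support} of $a$ is $\{x:a_x\ne0\}$. The Poisson bracket is
\begin{equation}\label{Eq: Bracket}
\{fu^x,gu^y\}=(f\,\partial_xg-g\,\partial_yf)\,u^{x+y}.
\end{equation}
Choose a bilinear form $\chi$ with $\chi(\beta,\gamma)+\chi(\gamma,\beta)=-(\beta,\gamma)$ and $\chi(\alpha_i,\alpha_j)\in d_i\ZZ\cap d_j\ZZ$. An orientation of the diagram gives one with $\chi(\alpha_i,\alpha_j)\ge0$ for $i\ne j$. Put $\chi_{pq}=\chi(\alpha_{i(p)},\alpha_{i(q)})$ and
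$$e_x=\prod_{p\ne q}(w_p-w_q)^{\chi_{pq}\max(x_p-x_q,0)}.$$

A \emph{wall} is a hyperplane $H$ with equation $h=w_p-w_q$. Let $\cO_H$ be the local ring of $\ft$ along $H$. The wall is \emph{real} if $p$ and $q$ have the same real color, and then we put $\theta=(1_p-1_q)/d_p$. Define
$$B_H=\begin{cases}\cO_H[Y][(u^\theta-1)/h]&\text{if $H$ is real},\\[2pt] \bigoplus_{x}\cO_H\,e_xu^x&\text{otherwise}.\end{cases}$$
Let $B=R[Y]\cap\bigcap_HB_H$, let $A=A(\bv)=B^W$, and let $\cM(\bv)=\Spec A$.

In the first case $B_H$ is a localization of a polynomial ring over $\cO_H$. In the second, the order of $e_x$ along $H$ is the maximum of two integral linear functions of $x$, so $B_H$ is an intersection of two Laurent polynomial rings. Hence $A$ is a normal domain. It does not depend on $\chi$. Indeed, changing $\chi(\alpha_i,\alpha_j)$ by $c$ and $\chi(\alpha_j,\alpha_i)$ by $-c$ is compensated by the Poisson automorphism
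$$u^x\mapsto u^x\prod_{i(p)=i,\ i(q)=j}(w_p-w_q)^{c(x_p-x_q)},$$
which along a real wall multiplies $u^\theta$ by a unit congruent to $1$.

If $H$ is real and $s\in W$ is its reflection, then checking on generators gives
\begin{equation}\label{Eq: Demazure}
b-u^{n\theta}s(b)\in hB_H\qquad(b\in B_H,\ n\in\ZZ).
\end{equation}

The algebra $A$ has two gradings. The \emph{charge} of $fu^x$ is $\ch x=\sum x_p\alpha_{i(p)}$. The \emph{degree} is given by $\deg w_p=2$ and $\deg u^x=\chi(\bv,\ch x)-\chi(\ch x,\bv)$. The bracket preserves charge and has degree $-2$. If $\gamma_t$ is the content of $\{p:x_p>t\}$, then $e_xu^x$ has degree
\begin{equation}\label{Eq: Delta}
\Delta(x)=-\sum_{\{p,q\}}(\alpha_{i(p)},\alpha_{i(q)})\,|x_p-x_q|=-\int_{\mathbb R}(\gamma_t,\bv-\gamma_t)\,dt\ \in\ZZ .
\end{equation}
This is twice the conformal dimension used in physics.

Choose weights $\kappa_p>0$ depending only on the color, and put
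$$\phi(x)=\sum_p\kappa_p|x_p|+\sum_{p,q}\kappa_p\kappa_q|x_p-x_q|.$$
This convex function is linear on the cones of a fan whose rays are spanned by the vectors $\pm1_S$. We have $\phi(x+y)=\phi(x)+\phi(y)$ exactly when $x$ and $y$ share a cone. Two distinct points of a $W$-orbit never share a cone, so
\begin{equation}\label{Eq: Strict}
\phi(y)<\phi(x)\qquad\text{for }y\in\conv(Wx)\smallsetminus Wx.
\end{equation}
We filter $A$ by the maximum of $\phi$ on the support.

The next lemma constructs the dressed monopole operators. The use of a straight path is adapted from Webster's extended category \cite{Web16}.

\begin{lemma}\label{Lemma: Basis}
For each $x\in Y$ there is a $\CC[\ft]^W$-linear map $M_x:\CC[\ft]^{W_x}\to A$ such that $M_x(f)$ is supported in $\conv(Wx)$ and its $u^x$-coefficient is $fe_x$. It sends homogeneous elements to homogeneous elements, and the coefficients of $M_x(1)$ depend only on the differences $w_p-w_q$. These maps give an isomorphism $\bigoplus_{x\in Y/W}\CC[\ft]^{W_x}\cong A$.
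\end{lemma}

\begin{proof}
We may assume that $\chi$ comes from an orientation. For $\xi,\eta\in\mathbb R^P$ put $n_{pq}(\xi)=\lfloor\chi_{pq}(\xi_p-\xi_q)+\frac12\rfloor$ and
$$e(\xi,\eta)=\prod(w_p-w_q)^{\max(n_{pq}(\eta)-n_{pq}(\xi),0)},$$
where the product is over ordered pairs whose wall is not real. Define $B(\xi)$ in the same way as $B$, with $e(\xi,y)$ in place of $e_y$. Then $B(\xi)=B$ for $\xi$ near $0$, and $e(\xi,\eta)B(\eta)\subset B(\xi)$. Suppose that $\eta$ is fixed by the affine reflection $\xi\mapsto s\xi+n\theta$ attached to a real wall. Then $b\mapsto u^{n\theta}s(b)$ preserves $B(\eta)$, and by \eqref{Eq: Demazure} so does
$$D:b\mapsto(b-u^{n\theta}s(b))/h.$$

Take $\varepsilon>0$ small and a generic point $\xi$ very close to $\varepsilon x$. Move $\eta$ along the segment from $x$ to $\xi$, carrying an element of $B(\eta)$ which starts as $u^x$. When moving from $\eta$ to $\eta'$, multiply by $e(\eta',\eta)$. On meeting a reflection hyperplane after leaving $x$, apply its operator $D$. These hyperplanes are met one at a time. They are given by $d_p(\eta_p-\eta_q)=n$, for real walls and $0<n<d_p(x_p-x_q)$.

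The polytopes $\Pi_\eta=\eta+\conv W(x-\eta)$ grow by dilation from their common vertex $x$, and a reflection fixing $\eta$ preserves $\Pi_\eta$. So the support stays inside $\Pi_\eta$. Each reflection that we meet sends $x$ to another vertex of $\Pi_\eta$, which lies in none of the earlier polytopes. Therefore $D$ simply divides the coefficient of $u^x$ by $h$. Also, $e$ is multiplicative along the segment.

We thus end with $b\in B$ such that $b_x=e_xV$, where $V=\prod(w_p-w_q)$ over the real walls with $x_p>x_q$. Its support lies in $\Pi_{\varepsilon x}$, which is contained in $\conv(Wx)$ and meets $Wx$ only in $x$. Put
$$M_x(f)=\frac1{|W_x|}\sum_{\sigma\in W}\sigma(fb/V).$$
Since $V$ is squarefree, pairing $\sigma$ with $s\sigma$ and using \eqref{Eq: Demazure} shows that $M_x(f)\in A$. The stated properties of $M_x$ follow from the construction.

The sum is direct by \eqref{Eq: Strict}. For surjectivity, take $a\in A$ and a point $x$ of its support with $\phi(x)$ maximal. By induction it suffices to show that $a_x/e_x$ has no poles, and only real walls need checking. By \eqref{Eq: Strict}, the part of $a$ on the line $x+\ZZ\theta$ is supported between $x$ and $sx$. Up to a monomial in $u$, it is a polynomial of degree at most $n=d_p|x_p-x_q|$ in $z=(u^\theta-1)/h$, and it lies in $\cO_H[z,(1+hz)^{-1}]$. By Gauss's lemma it lies in $\cO_H[z]$. So $a_x$ has a pole of order at most $n$, which is the order of the pole of $e_x$.
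\end{proof}

Let $d=d(\bv)$. For $S\subset P$ of content $\gamma$, put $m_\gamma=M_{1_S/d}(1)$. It has charge $\gamma/d$ and degree $-(\gamma,\bv-\gamma)/d$. Note that $m_\bv=u^{1_P/d}$ is a unit.

\begin{lemma}\label{Lemma: Graded}
We have $\gr A=F^W$, where $F=\bigoplus_{x\in Y}\CC[\ft]\,r^x$, with $r^xr^y=r^{x+y}$ if $x,y$ share a cone and $r^xr^y=0$ otherwise. The algebra $A$ is finite over the subalgebra $A'$ generated by $\CC[\ft]^W$, all $m_\gamma$, and $m_\bv^{-1}$.
\end{lemma}

\begin{proof}
Let $r^x$ be the symbol of $e_xu^x$. The first claim follows from Lemma \ref{Lemma: Basis}, because $e_xe_y=e_{x+y}$ on each cone. Next, $F$ is finite over the $\CC[\ft]$-algebra generated by the $r^{\pm1_S/d}$. Distinct members of the orbit of $r=r^{\pm1_S/d}$ multiply to zero, so $r^2=r\bar m$, where $\bar m$ is the orbit sum. This $\bar m$ is the symbol of $m_\gamma$ or of $m_{\bv-\gamma}m_\bv^{-1}$. Hence $F$ is finite over $\gr A'$, and the second claim follows.
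\end{proof}

Let $P=\bigsqcup P_a$ be a partition into blocks with contents $\beta_a$, and let $W'\subset W$ be the subgroup preserving each block. Let $\ft^\circ\subset\ft$ be the locus where coordinates from different blocks are distinct, and put $U=\ft^\circ/W'$.

\begin{proposition}[Factorization]\label{Prop: Factorization}
The map $U\to\ft/W$ is \'etale, and the identity of $R[Y]$ induces an isomorphism
$$\cM(\bv)\times_{\ft/W}U\cong\Big(\prod_a\cM(\beta_a)\Big)\Big|_U.$$
The bracket \eqref{Eq: Bracket} preserves $A$, this isomorphism is Poisson, and $\cM(\bv)$ has symplectic singularities.
\end{proposition}

\begin{proof}
Stabilizers of points of $\ft^\circ$ lie in $W'$. So the map is \'etale, and the base change of $B^W$ is $(B|_{\ft^\circ})^{W'}$. Over $\ft^\circ$ the walls between different blocks disappear, and the corresponding factors of $e_x$ become units. What remains are the conditions defining the algebras of the separate blocks, and these involve disjoint sets of variables. This gives the isomorphism.

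By Lemma \ref{Lemma: Basis}, $A$ is flat over $\CC[\ft]^W$. So outside codimension two, $\cM(\bv)$ is \'etale locally a product of Coulomb branches with $|P|\le2$. Each of these is either the smooth symplectic Coulomb branch of $(\mathrm{GL}_2,0)$, or an abelian Coulomb branch \cite[\S4]{BFN18}, possibly divided by a symplectic involution. By normality, the bracket is regular, and it is nondegenerate on the smooth locus.

The rest is Bellamy's argument \cite{Bel}. The subalgebra $B^{\mathrm{ab}}=\bigoplus_x\CC[\ft]\,e(0,x)u^x$ of $B$ is an abelian Coulomb branch algebra. Its spectrum has symplectic singularities \cite{Bel}, and so does the quotient by $W$ \cite[Proposition 2.4]{Bea}. Since $\cM(\bv)\to(\Spec B^{\mathrm{ab}})/W$ is birational and Poisson, the symplectic form is regular on any resolution of $\cM(\bv)$.
\end{proof}

By Kaledin \cite[Theorem 2.3]{Kal}, $\cM(\bv)$ has finitely many leaves, and they are locally closed subvarieties. The tori given by charge and degree are connected, so they preserve every leaf.

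\subsection{Center of mass and framing}\label{Sub: Center}
Let $\bar w$ be the mean of all $w_p$. Then $\{m_\bv,\bar w\}=m_\bv/d$. The flows of $\log m_\bv$ and $\bar w$ give an action of $Z=\mathbb G_a\times\Gm$. The first factor translates all $w_p$, and the second scales $u^x$ with weight proportional to $\sum x_p$. The map $(\bar w,m_\bv):\cM(\bv)\to\CC\times\CC^\times$ is equivariant, and $Z$ acts on the target transitively with a finite stabilizer $\Gamma$. We define
$$\cS(\bv)=\{\bar w=0,\ m_\bv=1\}\cong\{m_\bv=1\}/\mathbb G_a,$$
with the Poisson structure of a Hamiltonian reduction. Then
\begin{equation}\label{Eq: Center}
\cM(\bv)=(Z\times\cS(\bv))/\Gamma
\end{equation}
is a free quotient of the Poisson product of a symplectic surface and $\cS(\bv)$. The degree descends to $\CC[\cS(\bv)]$. By Lemma \ref{Lemma: Basis}, $\cS(\bv)$ is a cone if $\Delta(x)>0$ for all nonconstant $x$.

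For $\bv=\alpha_\infty+(\lambda-\mu)$, the framed Coulomb branch $\bW^\lambda_\mu$ is obtained by using only the differences $w_p-w_\infty$ and the $u^x$ with $x_\infty=0$. These commute with $w_\infty$ and $m_\bv$, so
\begin{equation}\label{Eq: Framed}
\cM(\bv)\cong T^*\Gm\times\bW^\lambda_\mu,\qquad\cS(\bv)\cong\bW^\lambda_\mu.
\end{equation}

\begin{remark}
These are the Coulomb branches of \cite[Appendix C]{NW} for the transposed Cartan matrix, with coweights $(d_px_p)$, up to rescaling the bracket on each component of the diagram. Indeed, the convolution algebra is free over $\CC[\ft]^W$, so it is the intersection of its localizations in codimension one, and these are given by the rings $B_H$; see \cite[Theorem 5.26]{BFN18}. For loops one uses that an adjoint summand cancels the root denominators \cite[\S6(vi)]{BFN18}. The two definitions in \cite{NW} agree when one of $c_{ij},c_{ji}$ divides the other for every edge \cite[Theorem C.7]{NW}. This covers finite and affine type, and the quivers of Conjecture \ref{Conj: DF}.
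\end{remark}

\section{Closure of a Leaf}\label{Sec: Closure}

Call a leaf of $\cM(\beta)$ \emph{central} if it lies over the small diagonal of $\ft/W$, where all $w_p$ are equal. For admissible $\beta$, write $y=u^{1_P/d_\beta}$. This symbol has charge $\beta/d_\beta$ and degree $0$. If $w$ is the coordinate on the diagonal, then $\{y,w\}=y/d_\beta$. Consider the following property.

\begin{itemize}
\item[$(*)$] $\cM(\beta)$ has a unique central leaf, and it lies in the closure of every leaf. Restriction to it is a Poisson surjection $\epsilon_\beta:A(\beta)\to\CC[w,y^{\pm1}]$. This map preserves charge and degree, restricts $\CC[\ft]^W$ to the diagonal, and sends $m_\beta$ to $y^{d_\beta/d(\beta)}$.
\end{itemize}

We will see in Section \ref{Sec: Central} that all admissible vectors satisfy $(*)$. For multiples of null roots that proof uses the present section, so for now we take $(*)$ as a hypothesis.

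Let $\tau=(\beta_1,\dots,\beta_n)$ be a decomposition of $\bv$ whose parts satisfy $(*)$, and choose blocks $P_a$ of content $\beta_a$. By factorization, the part over $U$ of the product of the central leaves maps onto an open subset $L^\circ_\tau$ of a leaf of $\cM(\bv)$. We call this leaf $L_\tau$. It has dimension $2n$.

We mark the objects of Section \ref{Sec: Coulomb} attached to $\cM_\tau$ with a subscript $\tau$, and we use the restriction of $\chi$ to define them. Thus $\ft_\tau\subset\ft$ consists of the functions constant on blocks, and $Y_\tau=\bigoplus_a\ZZ\,1_{P_a}/d_{\beta_a}$. For $x\in Y\cap Y_\tau$, the function $e_x$ restricts to the function $e_x$ of $\cM_\tau$. We take $\kappa_p=1$ on $P$, so that $\phi$ restricts to the function with weights $\kappa_a=|P_a|$.

Factorization followed by $\bigotimes\epsilon_{\beta_a}$ is a Poisson homomorphism
$$\rho:A\longrightarrow R_\tau[Y_\tau]^{W_\tau},$$
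whose kernel is the ideal of $\overline L_\tau$. It preserves the charge of each block and the polynomial degree in the variables $w$, hence also the degree. The charges of the blocks of $x\in Y$ are recorded by the $W'$-average $\bar x$. Therefore, for $b\in A$,
\begin{equation}\label{Eq: Average}
\text{the $u^z$-term of $\rho(b)$ is the image of }\sum_{\bar x=z}b_xu^x.
\end{equation}
In particular, $\rho(M_x(f))$ is supported in $\conv(Wx)$.

\begin{lemma}\label{Lemma: Regular}
$\rho(A)\subset A_\tau$.
\end{lemma}

\begin{proof}
We must check the condition at each wall $w_a=w_b$ of $\ft_\tau$. Factorization for the partition in which $P_a$ and $P_b$ are merged reduces this to $\tau=(\beta_1,\beta_2)$. If both parts equal the same real simple root, then $\rho$ is the identity. Otherwise the wall is not real, and $(\beta_1,\beta_2)\le0$.

Since $A_\tau$ is normal, Lemma \ref{Lemma: Graded} reduces us to showing that $\rho(m_\gamma)\in A_\tau$. This element is homogeneous. It commutes with $\rho(m_\bv)=u^{1_P/d}$, so it is translation invariant. Each of its terms is therefore a scalar multiple of $(w_1-w_2)^Ne_zu^z$, and we need $N\ge0$. The support and the charge of $m_\gamma$ give
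$$z=(s1_{P_1}+t1_{P_2})/d,\qquad 0\le s,t\le1,\qquad\gamma=s\beta_1+t\beta_2.$$
Comparing degrees, we get
\begin{align*}
2dN&=-(\gamma,\bv-\gamma)+(\beta_1,\beta_2)|s-t|\\
&=-s(1-s)(\beta_1,\beta_1)-t(1-t)(\beta_2,\beta_2)\\
&\qquad-2\min(s,t)\big(1-\max(s,t)\big)(\beta_1,\beta_2).
\end{align*}
A term on the right can be negative only if one part, say $\beta_2$, is a real simple root $\alpha_i$ and $t\notin\ZZ$. This does not happen. If $i$ is not in the support of $\beta_1$, then $t=\gamma_i$. If it is, then $d=d(\beta_1)$, and the condition $s/d\in d_{\beta_1}^{-1}\ZZ$ makes $s\beta_1$ integral. So $t\alpha_i=\gamma-s\beta_1$ is integral as well.
\end{proof}

\begin{proposition}\label{Prop: Closure}
The map $\cM_\tau\to\overline L_\tau$ given by $\rho$ is the normalization. It is an isomorphism if the distinct parts of $\tau$ are linearly independent and none is a proper multiple of a null root.
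\end{proposition}

\begin{proof}
By \eqref{Eq: Strict} and \eqref{Eq: Average}, $\rho$ is filtered, and the top terms of $\rho(M_x(f))$ sit at the points $z\in Wx\cap Y_\tau$. Such a $z$ is a vertex of $\conv(Wx)$, so only the $u^z$-term of $M_x(f)$ contributes to \eqref{Eq: Average}. That term is a regular function on $U$ times a monomial in the $m_{\beta_a}$, so its image is prescribed by $(*)$. It follows that $\gr\rho$ is induced by the homomorphism
$$F\to F_\tau,\qquad fr^x\mapsto\begin{cases}f|_{\ft_\tau}\,r^x&\text{if }x\in Y_\tau,\\0&\text{otherwise.}\end{cases}$$
This is finite, because $Y\cap Y_\tau$ has finite index in $Y_\tau$. Hence $\gr\rho$ and $\rho$ are finite.

Over the locus where the $w_a$ are distinct, $\ft_\tau/W_\tau\to\ft/W$ is injective, and $\cM_\tau\to\cM(\bv)$ is injective on fibers by factorization. So $\cM_\tau\to\overline L_\tau$ is birational. This proves the first claim.

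Under the hypotheses of the second claim, $Y_\tau\subset Y$. For $z\in Y_\tau$, the content of a level set of $z$ determines how many blocks of each type it contains. Hence $Wz\cap Y_\tau=W_\tau z$. On a given level set, the $k$-th power sum of the variables of color $i$ restricts to $\sum_\beta\beta_i\,\pi_{k,\beta}$, where $\pi_{k,\beta}$ is the power sum over the blocks of type $\beta$ in that level set. By linear independence, $\CC[\ft]^{W_z}\to\CC[\ft_\tau]^{(W_\tau)_z}$ is surjective. So $\gr\rho$ is surjective, and so is $\rho$.
\end{proof}

\section{Central Leaves}\label{Sec: Central}

In this section we work with $\cM(\beta)$, where $\beta=\sum v_i\alpha_i$, and prove the following.

\begin{theorem}\label{Thm: Central}
If $\beta$ is admissible, then it satisfies $(*)$. Otherwise $\cM(\beta)$ has no central leaf.
\end{theorem}

We begin with a lemma whose first assertion, without symmetrizers, is contained in \cite[Lemma 3.2]{Web26b}.

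\begin{lemma}\label{Lemma: Orbit}
A central leaf is a single $Z$-orbit, and so it is closed. Every function whose charge is not proportional to $\beta$ vanishes on it.
\end{lemma}

\begin{proof}
We may assume $|P|\ge2$. Let $J\ne0$ be the ideal of the closure of the leaf. On the normalized blowup of $J$, choose a prime divisor dominating the leaf, and let $\operatorname{val}$ be its valuation. Each derivation $\xi_f=\{f,\cdot\}$, $f\in A$, preserves $J$. So it lifts to the blowup and to its normalization \cite{Sei}, and it is tangent to the divisor. Thus $\operatorname{val}(\xi_fg)\ge\operatorname{val}(g)$ for all rational functions $g$. Extend $\operatorname{val}$ to the fraction field of $R[Y]$. The inequality persists, since along a divisor a finite cover is \'etale locally of the form $t\mapsto t^e$.

Put $u_p=u^{1_p/d_p}$ and $\vartheta_p(f)=d_p\,\xi_f(u_p)/u_p$. Then $\operatorname{val}\vartheta_p(f)\ge0$, and \eqref{Eq: Bracket} gives
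$$\{f,g\}=\sum_p\big(\vartheta_p(f)\,\xi_g(w_p)-\vartheta_p(g)\,\xi_f(w_p)\big).$$
The leaf is central, so $\operatorname{val}(w_p-\bar w)>0$. In the residue field we therefore have
$$\{f,g\}=\vartheta(f)\,\xi_g(\bar w)-\vartheta(g)\,\xi_f(\bar w),\qquad\vartheta=\textstyle\sum_p\vartheta_p.$$
Hence the bracket has rank at most two on the leaf. The leaf is $Z$-stable, so it is one orbit, which is closed by \eqref{Eq: Center}.

Let $\bar w_i$ be the mean of the variables of color $i$. If $a$ has charge $\sum c_i\alpha_i$, then $J$ contains $\{a,\bar w_i-\bar w_j\}=(c_i/v_i-c_j/v_j)a$. This gives the last claim.
\end{proof}

Next we estimate $\Delta$. We use the following result, which is the case of zero deformation parameter in \cite[Corollary 5.7 and Theorem 8.1]{CB}. The quiver with one vertex and one loop counts as extended Dynkin.

\begin{theorem}[Crawley-Boevey]\label{Thm: CB}
Let $Q$ be a connected quiver with symmetric form $[\,,]$, and let $\alpha$ be a fundamental vector with full support. Suppose that $[\gamma,\alpha-\gamma]\ge-1$ for some $0<\gamma<\alpha$. Then one of the following holds:
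\begin{itemize}
\item[(I)] $Q$ is extended Dynkin and $\alpha$ is a proper multiple of its null root.
\item[(II)] Some set of vertices $\mathcal K$ is joined to its complement by exactly one edge, and $\alpha$ equals $1$ at both ends of this edge.
\item[(III)] Some set of vertices $\mathcal K$ is joined to its complement by exactly one edge, and $\alpha$ equals $1$ at the end outside $\mathcal K$. Moreover $\mathcal K$ is extended Dynkin, its null root equals $1$ at the other end, and $\alpha|_{\mathcal K}$ is $k\ge2$ times this null root.
\end{itemize}
\end{theorem}

\begin{lemma}\label{Lemma: Delta}
Let $\beta$ be fundamental.
\begin{itemize}
\item[(1)] For $0<\gamma<\beta$ we have $(\gamma,\beta-\gamma)\le0$, with equality only if $\beta$ and $\gamma$ are multiples of the same null root. Hence $\Delta\ge0$. If $\beta$ is not a proper multiple of a null root, then $\Delta(x)>0$ for all nonconstant $x$.
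\item[(2)] If $\Delta(x)=1$ for some $x\in Y$, then $\beta$ is exceptional.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $\beta$ has support $I$. For $\gamma=\sum s_iv_i\alpha_i$ we have
$$(\gamma,\beta-\gamma)=\sum_{i<j}(\alpha_i,\alpha_j)v_iv_j(s_i-s_j)^2+\sum_iv_i(\alpha_i,\beta)s_i(1-s_i).$$
All terms are nonpositive. If all vanish, then the $s_i$ are equal and all $(\alpha_i,\beta)$ are zero. Together with \eqref{Eq: Delta}, this proves (1).

For (2), let $d=d(\beta)$ and fix a window $[N/d,(N+1)/d)$ with $N\in\ZZ$. We build an ordinary quiver $Q$. Its vertices of color $i$ are the intervals $[n/d_i,(n+1)/d_i)$ inside the window. For vertices $T,T'$ of colors $i,j$, put
$$[T,T']=(\alpha_i,\alpha_j)\,|T\cap T'|,$$
where $|\cdot|$ is length. This is an integer, because $d_i$ and $d_j$ divide $(\alpha_i,\alpha_j)$. It equals $c_{ii}$ on the diagonal and is nonpositive off it, so it is the form of a quiver. Let $\alpha$ take the value $v_i$ on the vertices of color $i$. Then $[T,\alpha]=(\alpha_i,\beta)/d_i\le0$.

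For a set of vertices $\mathcal K$, let $U_l$ be the union of its intervals of color $l$. The number of edges from $\mathcal K$ to its complement whose ends have the colors $l$ and $l'$ is
\begin{equation}\label{Eq: Cut}
-(\alpha_l,\alpha_{l'})\,|U_l\mathbin{\triangle}U_{l'}|.
\end{equation}
If all these numbers vanish, then all $U_l$ coincide. Their endpoints then lie in $\bigcap_l d_l^{-1}\ZZ=d^{-1}\ZZ$, so $\mathcal K$ is empty or everything. Thus $Q$ is connected and $\alpha$ is fundamental.

The $i$-th coordinate of $\gamma_t$ in \eqref{Eq: Delta} is constant on each interval of color $i$. These constants form a vector $\gamma$ for $Q$, and the window contributes $-[\gamma,\alpha-\gamma]$ to $\Delta(x)$. The contributions are nonnegative integers, so one window has $[\gamma,\alpha-\gamma]=-1$. We apply Theorem \ref{Thm: CB} to it. Case (I) is impossible, since there $[\gamma,\alpha-\gamma]=-[\gamma,\gamma]$ is even.

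In the other cases, let the distinguished edge have color $i$ at its end in $\mathcal K$ and color $j$ at the other end. Then $v_j=1$. By \eqref{Eq: Cut}, $U_l=U_{l'}$ for all other adjacent pairs of colors, while
\begin{equation}\label{Eq: One}
-(\alpha_i,\alpha_j)\,|U_i\mathbin{\triangle}U_j|=1.
\end{equation}
So deleting the edge $ij$ splits the diagram into components $I'\ni i$ and $I''\ni j$, and $U_l$ is constant on each. Write $\beta=\beta'+\beta''$ accordingly, and put $d'=d(\beta')$ and $d''=d(\beta'')$. The endpoints of $U_i$ lie in $\frac1{d'}\ZZ$, and those of $U_j$ lie in $\frac1{d''}\ZZ$.

In case (II) we have $v_i=1$. The first factor in \eqref{Eq: One} is a multiple of $\lcm(d',d'')$, and the second is a multiple of its inverse. Hence $-(\beta',\beta'')=-(\alpha_i,\alpha_j)=\lcm(d',d'')$, which is (E1).

In case (III), $\alpha\ge2$ on $\mathcal K$, so $U_j$ is empty. The same divisibility argument gives $-(\alpha_i,\alpha_j)=d'$. The set $\mathcal K$ consists of all intervals in $U_i$ with color in $I'$. So $\delta=\beta'/k$ is integral, and $\delta_i=1$. For $T\in\mathcal K$ of color $l$ we have $(\alpha_l,\beta')/d_l=[T,\alpha|_{\mathcal K}]=0$. Thus $\delta$ is a null root with $-(\delta,\beta'')=d'=d(\delta)$, which is (E2).
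\end{proof}

We note that a multiple of a null root is never exceptional. For any splitting of it into two vectors with disjoint supports, $-(\beta',\beta'')=(\beta',\beta')=(\beta'',\beta'')$ is divisible by both $2d(\beta')$ and $2d(\beta'')$. It would vanish if $\beta'$ were a multiple of a null root.

\begin{proof}[Proof of Theorem \ref{Thm: Central}]
\emph{Simple and good vectors.} Property $(*)$ is trivial for a simple root. If $\beta$ is good, then $\Delta(x)\ge2$ for all nonconstant $x$, by Lemma \ref{Lemma: Delta}. So $\cS(\beta)$ is a cone without functions of degree one. The bracket has degree $-2$, so the vertex is a leaf, and it lies in the closure of every leaf of $\cS(\beta)$. Its $Z$-orbit is a central leaf, and this is the only one because central leaves are closed. The group $\Gamma$ fixes the vertex. So the orbit has coordinate ring $\CC[\bar w,m_\beta^{\pm1}]$, and $(*)$ holds. This covers all null roots.

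\smallskip
\emph{Multiples of a null root.} Let $\beta=k\delta$ with $k\ge2$. Proposition \ref{Prop: Closure}, applied to $\tau=(\delta,\dots,\delta)$, gives a closed Poisson embedding
$$\cM_\tau=\Sym^k(T^*\Gm)\hookrightarrow\cM(k\delta).$$
Write $(w_a,y_a)$ for the coordinates on the left. By Lemma \ref{Lemma: Delta}(1), $A$ is nonnegatively graded, and $m_\gamma$ has degree zero only when $\gamma\in\ZZ\delta$. By Lemma \ref{Lemma: Graded}, the degree zero part $A_0$ is finite over $\CC[m_\delta,m_{2\delta},\dots,m_{k\delta}^{\pm1}]$. So $A_0$ is a domain of dimension at most $k$. It surjects onto $\CC[y_1^{\pm1},\dots,y_k^{\pm1}]^{S_k}$, and this surjection must be an isomorphism.

Thus $\Sym^k(T^*\Gm)$ contains the fixed locus $\Spec A_0$, onto which the degree action contracts $\cM(k\delta)$. Every leaf closure therefore meets $\Sym^k(T^*\Gm)$. It then contains a leaf of the symmetric power, and so it contains the small diagonal of the symmetric power. This diagonal is a central leaf, and it is the only one because central leaves are closed. Restriction to it is given by $w_a\mapsto w$ and $y_a\mapsto y$. It sends $m_{k\delta}=\prod y_a$ to $y^k$, which proves $(*)$.

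\smallskip
\emph{Vectors which are not fundamental.} From now on, suppose that $\beta$ is not simple and that $\cM(\beta)$ has a central leaf, with ideal $J$. We take $\chi$ from an orientation, and we show that $\beta$ is admissible.

If the support is disconnected, let $S\subset P$ correspond to one component. Then $u^{1_S}$ is a unit of $A$, and it lies in $J$ by Lemma \ref{Lemma: Orbit}. This is absurd. If $\beta=v\alpha_i$ with $i$ real and $v\ge2$, then $\cM(\beta)$ is the smooth space of based rational maps of degree $v$ \cite[Theorem 3.1]{BFN19}. Its only leaf is not central.

In the remaining cases, suppose that $c=(\beta,\alpha_i)/d_i$ is positive for some $i$. Then $i$ is real and lies in the support. We use the usual shifted Yangian relation; compare \cite[Appendix B]{BFN19} and \cite[\S4]{Web26b}. For $p$ of color $i$, let $x(p)=1_p/d_i$. The convex hull of these points contains no other lattice point, so $A$ contains
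$$E^+=\sum_{i(p)=i}w_p^{c-1}e_{x(p)}u^{x(p)},\qquad E^-=\sum_{i(p)=i}e_{-x(p)}u^{-x(p)}.$$
The terms of $\{E^+,E^-\}$ indexed by $p\ne q$ vanish, because
$$\partial_{w_p}\log e_{-x(q)}+\partial_{w_q}\log e_{x(p)}=-\frac1{w_p-w_q}+\frac1{w_p-w_q}=0.$$
The remaining terms give
$$\{E^+,E^-\}=\pm\frac1{d_i}\sum_{i(p)=i}\operatorname*{Res}_{z=w_p}\ z^{c-1}\prod_{q\in P}(z-w_q)^{-c_{i,i(q)}}\,dz=\pm\frac1{d_i},$$
since the integrand has no other finite poles and behaves like $z^{-1}$ at infinity. But $E^-\in J$ by Lemma \ref{Lemma: Orbit}, so $1\in J$. This contradiction shows that $\beta$ is fundamental.

\smallskip
\emph{Exceptional vectors.} Suppose that (E1) holds, and let $\ell=\lcm(d(\beta'),d(\beta''))$. Split $P=P'\sqcup P''$ accordingly. Each pair in $P'\times P''$ contributes a nonnegative multiple of $\ell$ to $-(\beta',\beta'')$, so exactly one pair $(p,q)$ contributes. Choose $x\in Y$ constant on $P'$ and on $P''$, with $x_p-x_q=1/\ell$. Then $e_{\pm x}u^{\pm x}$ lie in $A$, and in $J$ by Lemma \ref{Lemma: Orbit}. Their bracket is
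$$\partial_x(e_xe_{-x})=\pm\partial_x(w_p-w_q)=\pm1/\ell,$$
a contradiction.

Suppose that (E2) holds. Then $\cS(\beta)$ is a cone by Lemma \ref{Lemma: Delta}(1). The central leaf meets it in a finite set stable under the degree action, hence in the vertex. So the central leaf lies in every leaf closure. Let $\tau$ consist of $k$ copies of $\delta$ and of simple roots adding up to $\beta''$. By Proposition \ref{Prop: Closure}, $\overline L_\tau=\cM_\tau$, so $\cM_\tau$ has a central leaf too.

We now work in $\cM_\tau$. Since $-(\delta,\beta'')=d(\delta)$, there is exactly one part $\beta_b$ with $(\delta,\beta_b)\ne0$. For each of the $k$ indices $a$ with $\beta_a=\delta$, put $x(a)=1_a/d(\delta)$. Then $e_{x(a)}e_{-x(a)}=\pm(w_a-w_b)$, with a sign independent of $a$. Since $\chi(\delta,\delta)=0$, the functions $e_{\pm x(a)}$ involve no other variable of type $\delta$. So the elements $\sum_ae_{\pm x(a)}u^{\pm x(a)}$ of $A_\tau$ have bracket $\pm k/d(\delta)$. Both vanish on a central leaf by Lemma \ref{Lemma: Orbit}, which is again a contradiction.
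\end{proof}

\begin{remark}\label{Rem: Good}
If $\beta$ is not simple and $\Delta(x)\ge2$ for all nonconstant $x$, then the vertex of $\cS(\beta)$ gives a central leaf, so $\beta$ is admissible. For a proper multiple of a null root, $\Delta$ vanishes at some nonconstant $x$. Hence a nonsimple vector is good exactly when $\Delta\ge2$ on nonconstant $x$, which is the usual definition.
\end{remark}

\section{Transversal Slices}\label{Sec: Slices}

The passage from central leaves to all leaves follows the same principle as \cite[\S3]{Web26b}.

\begin{proof}[Proof of Theorem \ref{Thm: Main}]
By Theorem \ref{Thm: Central}, the leaf $L_\tau$ is defined for every decomposition, and (4) is Proposition \ref{Prop: Closure}. A point of the dense subset $L^\circ_\tau\subset L_\tau$ lies over a colored divisor $\sum_a\beta_a\cdot[w_a]$ with distinct $w_a$. So $L_\tau$ determines $\tau$.

Now let $L$ be any leaf. Choose a point of $L$ whose colored divisor $\sum_a\beta_a\cdot[w_a]$ has as many distinct points as possible. Near this point, factorization identifies $L$ with a product of leaves $L_a\subset\cM(\beta_a)$. By maximality, an open subset of each $L_a$ lies over the small diagonal, so $L_a$ is central. By Theorem \ref{Thm: Central}, each $\beta_a$ is admissible, and $L=L_\tau$ for $\tau=(\beta_a)$. This proves (1).

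In the factorization chart at a point of $L^\circ_\tau$, the leaves are the products $\prod_aL_{\tau_a}$, where $\tau_a$ is a decomposition of $\beta_a$. Such a product maps into $L_{\tau'}$, where $\tau'$ is the union of the $\tau_a$. By $(*)$, each of these products has the given point in its closure. This proves (2).

The same chart, combined with \eqref{Eq: Center}, gives an \'etale Poisson map from an open subset of $Z^n\times\prod_a\cS(\beta_a)$ to $\cM(\bv)$. Under it, $L_\tau^\circ$ corresponds to $Z^n$ times a zero-dimensional leaf in each factor. The choice of these leaves does not matter. Indeed, by (1) the only two-dimensional leaf of $\cM(\beta_a)$ is the central one, so $\Gamma$ permutes the zero-dimensional leaves of $\cS(\beta_a)$ transitively. This proves (3) along $L_\tau^\circ$. Hamiltonian flows carry the product decomposition to every other point of $L_\tau$.
\end{proof}

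\begin{proof}[Proof of Theorem \ref{Thm: KM}]
Apply Theorem \ref{Thm: Main} to $\bv=\alpha_\infty+(\lambda-\mu)$, using \eqref{Eq: Framed}. Exactly one part of a decomposition involves $\alpha_\infty$. Write it as $\beta_0=\alpha_\infty+(\lambda-\nu)$. Then $\cS(\beta_0)=\bW^\lambda_\nu$, which gives the leaves and slices.

If the other parts are simple roots, then their factors in the slice are points, and the closure of the leaf is $\cM_\tau$. We have $d_{\beta_0}=1$ and $(\beta_0,\alpha_i)=-d_i\nu_i$. The value of $(\beta_0,\beta_0)$ plays no role, since $\beta_0$ occurs once. Hence $\cM_\tau=T^*\Gm\times\bW^\nu_\mu$. The embedding respects $m_\bv$ and the translation action, so it descends to $\bW^\nu_\mu\subset\bW^\lambda_\mu$.
\end{proof}

\begin{example}\label{Ex: Finite}
Let $\nu<\lambda$ be dominant and put $\beta=\alpha_\infty+(\lambda-\nu)$. If $\beta=\beta'+\beta''$ with $\beta'$ supported on $I$, then $d(\beta'')=1$ and $-(\beta',\beta'')\ge(\beta',\beta')$. In finite type the right side is at least $2d(\beta')$. This shows that $\beta$ has connected support, that $(\beta,\alpha_\infty)\le0$, and that $\beta$ is not exceptional. No fundamental vector is supported on $I$, so we recover the leaves and slices of \cite{MW19,Zho20}.

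In affine type, twisted or not, the same estimate applies unless $\beta'$ is a multiple of the null root $\delta$. Suppose that $\ell=\sum_id_i\delta_i\lambda_i/d(\delta)$ is positive. Then the leaves are indexed by a dominant $\nu\le\lambda$ and a partition $(k_1,\dots,k_r)$ with $\nu-(\sum k_a)\delta\ge\mu$. The only exception is that $\nu=\lambda-k\delta$, $k\ge1$, is excluded when $\ell=1$. The transversal slice is $\bW^\lambda_\nu\times\prod_a\cS(k_a\delta)$. In affine type $A$ this stratification is due to \cite{NT}.
\end{example}

\subsection{Conical structure}
All factors in Theorem \ref{Thm: Main}(3) are cones, except for $\cS(k\delta)$ with $k\ge2$. Its germ is expected to be that of a centered instanton moduli space. We do not prove this identification, but we can show that the germ is conical.

\begin{proposition}
The completed local ring of every transversal slice in Theorem \ref{Thm: Main} is the completion of a positively graded Poisson algebra whose bracket has negative degree.
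\end{proposition}

\begin{proof}
It suffices to treat $\cS(k\delta)$ at the point $w_a=0$, $y_a=1$ of the symmetric power. Let $\mathfrak m$ be its maximal ideal. The degrees on $\mathfrak m/\mathfrak m^2$ are nonnegative. By the proof of Theorem \ref{Thm: Central}, the degree zero part is the cotangent space of $\{\prod y_a=1\}/S_k$. It has the basis $\sum_a(\log y_a)^j$, $2\le j\le k$.

Lift $\sum_aw_ay_a$ to a function of degree two on $\cS(k\delta)$. Its Hamiltonian derivation preserves $\mathfrak m$ and the degree. After scaling, it sends $\log y_a$ to $y_a-\frac1k\sum_by_b$. So it has eigenvalues $2,\dots,k$ on the degree zero part of $\mathfrak m/\mathfrak m^2$.

The semisimple part of this derivation grades the completed local ring by $\CC$, compatibly with the bracket and the degree. Compose this grading with a $\mathbb Q$-linear retraction $\CC\to\mathbb Q$, and add a large multiple of the degree. The resulting grading is positive on $\mathfrak m/\mathfrak m^2$ and negative on the bracket.
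\end{proof}

\subsection{Decay and fission}
It remains to pass from $\cM(\bv)$ to $\cS(\bv)$.

\begin{proof}[Proof of Corollary \ref{Cor: DF}]
By \eqref{Eq: Center}, the leaves of $\cS(\bv)$ are the connected components of the sets $L_\tau\cap\cS(\bv)$. We may count them inside $L^\circ_\tau$, which is open, dense and $Z$-stable. It is the quotient by $W_\tau$ of the space of tuples $(w_a,y_a)$ with distinct $w_a$. On it we have
$$m_\bv=\prod_ay_a^{d_{\beta_a}/d(\bv)}.$$
This is the $g$-th power of a primitive $W_\tau$-invariant character, where $g$ is the number in the statement. So $\{\bar w=0,\ m_\bv=1\}$ has $g$ components in $L_\tau^\circ$.

If $\bv$ is good, then the decomposition $(\bv)$ gives the vertex, and the decomposition into simple roots gives the smooth locus. A third decomposition exists exactly when there is a nonsimple admissible vector $\beta<\bv$.
\end{proof}

\begin{example}\label{Ex: Counter}
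Take two vertices with $c_{00}=0$, $c_{11}=2$, $d_0=1$, $d_1=\ell\ge2$ and $(\alpha_0,\alpha_1)=-\ell$. The vector $\bv=k\alpha_0+\alpha_1$ is good for $k\ge2$. Let $q$ be the element of color $1$. As $x$ ranges over $Y$, the integers $\ell(x_p-x_q)$, $p\ne q$, range over all $k$-tuples whose entries are congruent modulo $\ell$. The definition of $A$ then gives
$$\cS(\bv)=T^*\CC^k/G(\ell,\ell,k),$$
where $G(\ell,\ell,k)$ is the imprimitive reflection group. The decomposition $(k_1\alpha_0,\dots,k_r\alpha_0,\alpha_1)$ accounts for $\gcd(\ell,k_1,\dots,k_r)$ leaves. For $k=\ell=2$ we get $(\CC^2/\pm1)\times(\CC^2/\pm1)$. It has four leaves, while $\bv$ has only the three decompositions $(\bv)$, $(2\alpha_0,\alpha_1)$ and $(\alpha_0,\alpha_0,\alpha_1)$. So Conjecture \ref{Conj: DF} is false without the multiplicities of Corollary \ref{Cor: DF}.
\end{example}

\end{document}
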